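# Polylogarithmic hardness of Multicut, Sparsest Cut and Min UnCut

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that undirected Multicut, Sparsest Cut with general demands, and Min UnCut cannot be approximated within $(\log N)^{1/10-o(1)}$ unless NP has quasi-polynomial-time algorithms. The best approximation ratio for each of them is therefore $(\log N)^{\Theta(1)}$. The previous lower bounds, including those of 2026, rule out constant factors. For Steiner Multicut, Requirement Cut and four of the multiway cut problems with representatives of Bérczi, Király and Szabo, we prove hardness $(\log N)^{11/10-o(1)}$. We also show that these problems have no $O(\log N)$-approximation unless P = NP. The main reduction starts from the PCP theorem and does not use Unique Games.

## 1. Introduction

Graphs are undirected, have $N$ vertices, and have nonnegative rational capacities. We write $c(S)$ for the total capacity of the edges with exactly one end in $S$.

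- **Multicut:** delete edges of minimum capacity to disconnect every pair in a given list.
- **Sparsest Cut:** given demands on pairs, minimize $c(S)$ divided by the demand that $S$ separates.
- **Min UnCut:** find a bipartition minimizing the capacity of the uncut edges.
- **Steiner Multicut:** given groups of vertices, delete edges of minimum capacity so that no group lies within one component. **Requirement Cut** prescribes, for each group, a minimum number of components it must meet.
- **Fixed-to-Single** [BKS]: given a root and groups, separate the root from at least one vertex of every group at minimum capacity.

Bérczi, Király and Szabo [BKS] also define Some-to-Some, Some-to-Single and Some-to-All. They show that the first is equivalent to Steiner Multicut. They give value-preserving reductions from Fixed-to-Single to the other two. For problems with groups, $N$ counts vertices plus groups.

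### Previous results

| Problem | Best approximation | Previous hardness | This paper |
|---|---|---|---|
| Multicut | $O(\log N)$ [GVY] | every constant | $(\log N)^{1/10-o(1)}$ |
| Sparsest Cut | $O(\sqrt{\log N})$ [CNR] | every constant | $(\log N)^{1/10-o(1)}$ |
| Min UnCut | $O(\sqrt{\log N})$ [ACMM] | every constant | $(\log N)^{1/10-o(1)}$ |
| Steiner Multicut, Requirement Cut | $O(\log^2N)$ [NR, GNR] | $\Omega(\log N)$ [NR] | $(\log N)^{11/10-o(1)}$ |

Hardness of every constant factor was first derived from the Unique Games Conjecture; see [CKKRS, KV]. A quantitatively stronger conjecture gives $\Omega(\sqrt{\log\log N})$ [CKKRS]. In September 2026, OpenAI announced a proof of the Unique Games Conjecture [O1]. It also announced direct proofs that every constant factor is NP-hard for Min UnCut [O2] and for uniform Sparsest Cut [O3]. Those theorems concern fixed constants, and we use none of them.

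To our knowledge, no $(\log N)^{\Omega(1)}$ lower bound was known for any of the first three problems, even assuming the Unique Games Conjecture. Such bounds are known for Metric Labeling [CN] and 0-Extension [CZ], where the input supplies a metric on the labels.

### New results

**Theorem 1.** There is a constant $c_0>0$ such that, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\operatorname{polylog}n})$, no polynomial-time algorithm approximates Multicut, Sparsest Cut or Min UnCut within
$$c_0\,\frac{(\log N)^{1/10}}{(\log\log N)^{3/5}}.$$

**Theorem 2.** Consider any of Steiner Multicut, Requirement Cut, Fixed-to-Single, Some-to-Some, Some-to-Single and Some-to-All.

1. For every constant $C$, approximation within $C\log N$ is NP-hard.
2. Under the assumption of Theorem 1, there is no polynomial-time $(\log N)^{11/10-\varepsilon}$-approximation for any $\varepsilon>0$.

Both theorems follow from one reduction. An *antipodal instance* consists of a capacitated graph on a set $V$, a fixed-point-free involution $x\mapsto -x$ of $V$, and a rational probability measure $\mu$ on $V$ with $\mu(x)=\mu(-x)$. For $S\subseteq V$, put
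$$\operatorname{sep}(S)=\mu\{x:\text{ exactly one of }x,-x\text{ lies in }S\}.$$

**Theorem 3.** Given a 3CNF formula $\varphi$ of length $n\ge2$ and an integer $R\ge2$, one can construct deterministically, in time $n^{\operatorname{poly}(R)}$, an antipodal instance with
$$\log|V|=O\big(R^{10}\log^6R+R^4\log^3R\cdot\log n\big)$$
and the following properties.

- If $\varphi$ is satisfiable, some $S$ contains exactly one vertex of each antipodal pair and has $c(S)\le10$.
- If $\varphi$ is unsatisfiable, every $S$ has $c(S)\ge\frac R{40}\operatorname{sep}(S)$.

### Method and credits

Sections 2 and 3 produce a collection of *views*, each with a set of allowed vectors in a common space of dimension $\operatorname{poly}(R)$. A satisfying assignment picks one allowed vector per view, with neighbouring picks at distance $O(1/R)$. For an unsatisfiable formula, even short linear combinations of allowed vectors cannot stay close across neighbouring views unless they are small.

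Section 4 replaces each view by the cells of the arrangement of hyperplanes normal to its allowed vectors. The intended cut is a halfspace. An arbitrary cut is a union of cells, so its smoothed gradient is a combination of allowed vectors. The capacity of the cut bounds the coefficients.

An arrangement of $h$ hyperplanes in $\mathbb R^d$ has at most $(h+1)^d$ cells, while the long code on $h$ labels has $2^h$ positions. This saving makes the gap polylogarithmic.

Several ingredients come from earlier work.

- Using an independent constraint for every pair of provers follows Chuzhoy and Naor [CN].
- Our tensorization argument is in the style of Dinur and Steurer [DS].
- Halfspace encodings appear in Eldan and Moshkovitz [EM]. Gaussian threshold queries and smoothed gradients appear in [O2].
- The semidefinite integrality gap of [O4] uses several arrangements on one space and expands gradients in their normals.
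- Inequality (2) below is Maurey's sampling argument, as in Oliveira's transfer principle [Ol].

The new points are the hardness statement for linear combinations in low dimension (Proposition 7) and its composition with arrangements, which handles cuts of every size.

### Results used as black boxes

**PCP theorem** [AS, ALMSS]. There are a constant $\varepsilon_0\in(0,1)$, a finite alphabet $\Sigma$, and a polynomial-time map from formulas $\varphi$ to nonempty lists $E_0$ of constraints $e=(u_e,v_e,P_e)$. The variables $u_e$ and $v_e$ come from two disjoint sets, and $\emptyset\ne P_e\subseteq\Sigma^2$ is the set of allowed pairs of values. If $\varphi$ is satisfiable, some assignment satisfies all constraints. Otherwise, every assignment violates at least an $\varepsilon_0$ fraction.

**Random projections** [Ach]. Let $G$ have $d$ rows and independent uniform entries $\pm d^{-1/2}$. For each vector $z$,
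$$\Pr\big[\,\big||Gz|^2-|z|^2\big|>|z|^2/2\,\big]\le2e^{-d/24}.$$

**Set Cover** [RS, DS], used only for Theorem 2. There are $\beta>0$ and a polynomial-time map from formulas of length $n$ to Set Cover instances together with an integer $k\ge1$. Satisfiable formulas give a cover of size at most $k$. For unsatisfiable formulas, every cover has size at least $\beta k\log n$.

Throughout, $|z|$ is the Euclidean norm of a vector and $\mathbf 1_\alpha$ is the standard basis vector indexed by $\alpha$.

## 2. A labeling problem with high overlap

### 2.1 One constraint

Form a list $E$ from $|E_0|$ copies of $E_0$, together with a *free* constraint $(u_e,v_{e'},\Sigma^2)$ for every $(e,e')\in E_0^2$. Half of the constraints of $E$ are free. A random free constraint has independent endpoints, and their marginal distributions are the same as in $E$.

**Lemma 4.** Suppose $\varphi$ is unsatisfiable, and put $\delta=\varepsilon_0/320$. Let $f(e,\alpha,\alpha')\ge0$ be defined for $e\in E$ and $(\alpha,\alpha')\in P_e$. For uniform $e\in E$, define
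$$w_e=\sum_{\alpha,\alpha'} f(e,\alpha,\alpha'),$$
$$x_u=\mathbb E\Big[\sum_{\alpha,\alpha'} f(e,\alpha,\alpha')\mathbf 1_\alpha\Bigm|u_e=u\Big],\qquad 
y_v=\mathbb E\Big[\sum_{\alpha,\alpha'} f(e,\alpha,\alpha')\mathbf 1_{\alpha'}\Bigm|v_e=v\Big].$$
Then $\mathbb E|x_{u_e}|^2+\mathbb E|y_{v_e}|^2\le(2-\delta)\,\mathbb Ew_e^2$.

*Proof.* The left side is convex in $f$. Keeping the $w_e$ fixed, we may therefore assume that each $f(e,\cdot,\cdot)$ is supported on a single pair $(\alpha_e,\alpha'_e)\in P_e$. Normalize so that $\mathbb Ew_e^2=1$, and put
$$p_e=|w_e\mathbf 1_{\alpha_e}-x_{u_e}|,\qquad p'_e=|w_e\mathbf 1_{\alpha'_e}-y_{v_e}|.$$
Conditional expectation is an orthogonal projection, so
$$D:=2-\mathbb E|x_{u_e}|^2-\mathbb E|y_{v_e}|^2=\mathbb E(p_e^2+p_e'^2).$$
We must show that $D\ge\delta$.

The norms $|x_{u_e}|$ and $|y_{v_e}|$ differ from $w_e$ by at most $p_e$ and $p'_e$, respectively. Free constraints have independent endpoints, so
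$$\operatorname{Var}|x_{u_e}|\le\mathbb E\big[(|x_{u_e}|-|y_{v_e}|)^2\bigm|e\text{ free}\big]\le4D.$$
Thus $w$ is within $3\sqrt D$, in $L^2$, of the nonnegative constant $\mathbb E|x_{u_e}|$. Since $\|w\|_2=1$, that constant is within $3\sqrt D$ of $1$. Hence $\|w-1\|_2\le6\sqrt D$.

By Markov's inequality, outside an event of probability at most $144D+16D$ we have $w_e>1/2$ and $p_e,p'_e<1/4$. In that case $\alpha_e$ is the unique largest coordinate of $x_{u_e}$, and $\alpha'_e$ is the unique largest coordinate of $y_{v_e}$.

Assign to each variable the index of a largest coordinate of its vector. This violates at most a $160D$ fraction of $E$. Therefore $160D\ge\varepsilon_0/2$. ∎

### 2.2 A constraint for every pair of sites

Set
$$t=\lceil8/\delta\rceil\lceil\log_2R\rceil,\qquad \ell=tR^2.$$

A *frame* $q$ assigns a constraint $e_{ij}=e_{ji}\in E$ to each pair of distinct *sites* $i,j\in[\ell]$. For $i<j$, site $i$ *holds* the variable $u_{e_{ij}}$ and site $j$ holds $v_{e_{ij}}$.

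A *label* is an array $a=(a_{ij})_{i\ne j}$ over $\Sigma$. The entry $a_{ij}$ is a value for the variable of $e_{ij}$ held by $i$. The label is *allowed* for $q$ if $(a_{ij},a_{ji})\in P_{e_{ij}}$ for all $i<j$. Write $a_j=(a_{ji})_{i\ne j}$ for row $j$, and define the unit vector
$$\psi(a)=\ell^{-1/2}\sum_{j=1}^{\ell}\mathbf 1_{(j,a_j)}.$$
Thus $\langle\psi(a),\psi(a')\rangle$ is the fraction of rows on which $a$ and $a'$ agree entirely.

Let $q^{-i}$ record the constraints $e_{jk}$ with $j,k\neq i$ and, for each $j\ne i$, only the variable of $e_{ij}$ held by $j$. To sample *neighbouring frames* $(q,q')$, choose $q$ and $i$ uniformly. Then choose $q'$ uniformly subject to $q'^{-i}=q^{-i}$. Given $i$ and $q^{-i}$, the two frames are independent and identically distributed.

For a function $f(q,a)$ on frames and their allowed labels, put $\xi_q=\sum_af(q,a)\psi(a)$ and
$$B(f)=\mathbb E\langle\xi_q,\xi_{q'}\rangle=\mathbb E_i\,\mathbb E\big|\mathbb E[\xi_q\mid q^{-i}]\big|^2 .$$

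**Lemma 5.** If $\varphi$ is unsatisfiable and $f\ge0$, then
$$B(f)\le(1-\delta/4)\,\mathbb E_q\Big(\sum_af(q,a)\Big)^2.$$

*Proof.* Let $W=\mathbb E_q(\sum_af(q,a))^2$. We have $B(f)=\ell^{-2}\sum_{i,j}B_{ij}$, where
$$B_{ij}=\mathbb E\Big|\mathbb E\Big[\sum_af(q,a)\mathbf 1_{a_j}\Bigm|q^{-i}\Big]\Big|^2 .$$
Jensen's inequality gives $B_{ii}\le W$.

Fix $i<j$, and write $q=(\omega,e)$, where $e=e_{ij}$ and $\omega$ lists the other constraints. Replacing $\mathbf 1_{a_j}$ by $\mathbf 1_{a_{ji}}$ merges nonnegative coordinates, which cannot decrease a Euclidean norm. Also, $q^{-i}$ is a function of $(\omega,v_e)$. By Jensen's inequality,
$$B_{ij}\le\mathbb E\Big|\mathbb E\Big[\sum_af(q,a)\mathbf 1_{a_{ji}}\Bigm|\omega,v_e\Big]\Big|^2.$$
In the same way,
$$B_{ji}\le\mathbb E\Big|\mathbb E\Big[\sum_af(q,a)\mathbf 1_{a_{ij}}\Bigm|\omega,u_e\Big]\Big|^2.$$
For each $\omega$, apply Lemma 4 to
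$$f_\omega(e,\alpha,\alpha')=\sum_{a:\ a_{ij}=\alpha,\ a_{ji}=\alpha'}f((\omega,e),a).$$
Averaging over $\omega$ gives $B_{ij}+B_{ji}\le(2-\delta)W$. Summing over all pairs,
$$B(f)\le\Big(1-\delta\,\frac{\ell-1}{2\ell}\Big)W\le(1-\delta/4)W.\qquad∎$$

### 2.3 Tensorization

A *view* is a $t$-tuple of frames. Let $Q$ be the set of views and $A$ the set of $t$-tuples of labels. For $q\in Q$, let $A_q\subseteq A$ be the tuples that are allowed in every coordinate. Each $A_q$ is nonempty. Define
$$\Psi(a^1,\dots,a^t)=\psi(a^1)\otimes\dots\otimes\psi(a^t).$$
Neighbouring views $(q,q')$ consist of $t$ independent pairs of neighbouring frames. Both marginals are uniform on $Q$. The sizes are
$$\log|A|=O(R^4\log^3R),\qquad\log|Q|=O(R^4\log^3R\cdot\log n).\tag{1}$$

**Lemma 6.**

(a) If $\varphi$ is satisfiable, there are $a_q\in A_q$ with $|\Psi(a_q)-\Psi(a_{q'})|^2\le2/R^2$ for all neighbouring views.

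(b) Suppose $\varphi$ is unsatisfiable. For real coefficients $f(q,a)$, put $\xi_q=\sum_{a\in A_q}f(q,a)\Psi(a)$ and $w_q=\sum_{a\in A_q}|f(q,a)|$. Then
$$\mathbb E\langle\xi_q,\xi_{q'}\rangle\le R^{-2}\,\mathbb Ew_q^2.$$

*Proof.* (a) Read all labels from one assignment satisfying $E$. When $q^{-i}=q'^{-i}$, the labels of the two frames agree outside row $i$. For neighbouring views, therefore,
$$\langle\Psi(a_q),\Psi(a_{q'})\rangle\ge(1-1/\ell)^t\ge1-R^{-2}.$$

(b) All inner products $\langle\Psi(a),\Psi(a')\rangle$ are nonnegative, so we may assume $f\ge0$. For a single frame, $B(f)=|Mf|^2$, where $M$ is the nonnegative matrix
$$M\big((i,z,j,b),(q,a)\big)=\ell^{-1}\sqrt{\Pr[q^{-i}=z]}\;\Pr[q\mid q^{-i}=z]\;[a_j=b].$$
Here $[a_j=b]$ is an indicator. By independence of the coordinates, the corresponding form for $t$ frames is $|M^{\otimes t}f|^2$.

Put $\lambda=1-\delta/4$. We show by induction on $t$ that $|M^{\otimes t}f|^2\le\lambda^t\,\mathbb Ew_q^2$. The case $t=1$ is Lemma 5. For the inductive step, separate the first coordinate $(q^1,a^1)$. For each row index $y$ of $M^{\otimes(t-1)}$, let
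$$h_y(q^1,a^1)=\big(M^{\otimes(t-1)}f(q^1,a^1,\cdot)\big)(y)\ge0.$$
Lemma 5 and the inductive hypothesis give
$$|M^{\otimes t}f|^2=\sum_y|Mh_y|^2\le\lambda\,\mathbb E_{q^1}\Big|M^{\otimes(t-1)}\sum_{a^1}f(q^1,a^1,\cdot)\Big|^2\le\lambda^t\,\mathbb Ew_q^2.$$
Finally, $\lambda^t\le e^{-\delta t/4}\le R^{-2}$. ∎

## 3. Reducing the dimension

Put $m=R^2+1$. Let $\mathcal Z$ be the set of sums of $m$ vectors from $\{\pm\Psi(a):a\in A\}$, with repetition allowed. Then $|\mathcal Z|\le(2|A|)^m$. By a union bound, for some
$$d=O(m\log|A|)=O(R^6\log^3R)$$
there is a matrix $G$ with $d$ rows and entries $\pm d^{-1/2}$ such that the quadratic form $\Delta(z)=|Gz|^2-|z|^2$ satisfies
$$|\Delta(z)|\le|z|^2/2\qquad\text{for all }z\in\mathcal Z.$$

We find $G$ deterministically in time $2^{\operatorname{poly}(R)}$. Fix its entries one at a time, keeping the conditional expected number of violated $z$ below $1$. Each $\ell^{t/2}z$ is an integer vector whose entries have absolute sum at most $m\ell^t$. So dynamic programming computes exactly the conditional distribution of each coordinate of $Gz$, and then that of $|Gz|^2$.

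Define
$$\theta(a)=G\Psi(a)\in\mathbb R^d.$$
Since $m\Psi(a)\in\mathcal Z$, we have $\frac12\le|\theta(a)|^2\le\frac32$. Each $\theta(a)$ is a positive multiple of an integer vector with entries of absolute value at most $\ell^t$.

We claim that, for all real coefficients,
$$\xi=\sum_{a\in A}f(a)\Psi(a),\quad\sum_a|f(a)|\le w\quad\Longrightarrow\quad|\Delta(\xi)|\le\frac{|\xi|^2}2+\frac{w^2}{R^2}.\tag{2}$$

To prove this, assume $w=\sum_a|f(a)|>0$. Let $Y$ equal $\operatorname{sign}(f(a))\Psi(a)$ with probability $|f(a)|/w$. Let $z\in\mathcal Z$ be the sum of $m$ independent copies of $Y$. Every quadratic form $\Phi$ satisfies
$$\mathbb E\Phi(z)=m(m-1)\Phi(\xi)/w^2+m\,\mathbb E\Phi(Y).$$
Applying this to $\Delta$ and to $|\cdot|^2$ gives
$$\frac{m(m-1)}{w^2}|\Delta(\xi)|\le\frac12\mathbb E|z|^2+\frac m2=\frac{m(m-1)}{2w^2}|\xi|^2+m,$$
which is (2).

**Proposition 7.**

(a) If $\varphi$ is satisfiable, there are $a_q\in A_q$ with $|\theta(a_q)-\theta(a_{q'})|^2\le7/R^2$ for all neighbouring views.

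(b) Suppose $\varphi$ is unsatisfiable. Let $\tau_q=\sum_{a\in A_q}f(q,a)\theta(a)$ with real coefficients, and let $w_q=\sum_a|f(q,a)|$. If $|\tau_q|\le\kappa$ for all $q$, then
$$\mathbb E|\tau_q|^2\le\frac32\,\mathbb E|\tau_q-\tau_{q'}|^2+\frac{9\kappa}R\,\mathbb Ew_q.$$

*Proof.* Part (a) follows from Lemma 6(a) and (2) with $w=2$.

For (b), put $\xi_q=\sum_af(q,a)\Psi(a)$ and $W=R^{-2}\,\mathbb Ew_q^2$. Apply (2) to $\xi_q-\xi_{q'}$ with $w=w_q+w_{q'}$. This gives
$$\tfrac12\mathbb E|\xi_q-\xi_{q'}|^2\le\mathbb E|\tau_q-\tau_{q'}|^2+4W.$$
By Lemma 6(b),
$$\mathbb E|\xi_q|^2=\tfrac12\mathbb E|\xi_q-\xi_{q'}|^2+\mathbb E\langle\xi_q,\xi_{q'}\rangle\le\mathbb E|\tau_q-\tau_{q'}|^2+5W.$$
Applying (2) to $\xi_q$ now yields
$$\mathbb E|\tau_q|^2\le\tfrac32\,\mathbb E|\tau_q-\tau_{q'}|^2+9R^{-2}\,\mathbb Ew_q^2.\tag{3}$$

Call $q$ *heavy* if $w_q>\kappa R$, and let $p$ be the fraction of heavy views. Setting the coefficients of all heavy views to zero decreases $\mathbb E|\tau_q|^2$ by at most $\kappa^2p$. It increases $\mathbb E|\tau_q-\tau_{q'}|^2$ by at most $2\kappa^2p$. Applying (3) to the modified coefficients therefore gives
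$$\mathbb E|\tau_q|^2\le\tfrac32\,\mathbb E|\tau_q-\tau_{q'}|^2+4\kappa^2p+\frac{9\kappa}R\,\mathbb E[w_q;\ q\text{ not heavy}].$$
Since $\kappa^2p\le\frac\kappa R\,\mathbb E[w_q;\ q\text{ heavy}]$, the claim follows. ∎

## 4. The graph: proof of Theorem 3

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^d$. For a hyperplane $h$ through the origin, let $\gamma_h$ be the standard Gaussian probability measure on $h$. We first use real weights, and round them in Section 4.4.

### 4.1 Construction

For a view $q$, let $\mathcal H_q$ be the set of distinct hyperplanes $\theta(a)^\perp$ with $a\in A_q$. A *cell* of $q$ is a connected component of $\mathbb R^d\setminus\bigcup\mathcal H_q$. Up to a $\gamma_h$-null set, the other hyperplanes divide each $h\in\mathcal H_q$ into *facets*. Each facet borders exactly two cells.

The vertices are the pairs $(q,C)$, where $C$ is a cell of $q$. Put
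$$-(q,C)=(q,-C),\qquad\mu(q,C)=\gamma(C)/|Q|.$$
The involution has no fixed point because $\mathcal H_q\ne\emptyset$. There are two kinds of edges.

- **Wall edges.** For each facet $D\subseteq h\in\mathcal H_q$, join the two cells of $q$ that it borders, with capacity $\gamma_h(D)/|Q|$.
- **Overlap edges.** For each ordered pair $(q,q')$ of neighbouring views, join $(q,C)$ to $(q',C')$ with capacity $R\cdot\Pr[(q,q')]\cdot\gamma(C\cap C')$.

Loops are discarded, and capacities of parallel edges are added.

For $S\subseteq V$, let $F_q$ be the indicator function of the union of the cells $C$ with $(q,C)\in S$. Fix a unit normal $\nu_h$ for each $h\in\mathcal H_q$. For $z$ in a facet of $h$, let $J_{q,h}(z)\in\{0,\pm1\}$ be the jump of $F_q$ at $z$ in direction $\nu_h$. Define
$$\operatorname{per}_q=\sum_{h\in\mathcal H_q}\int_h|J_{q,h}|\,d\gamma_h.$$
With $X\sim\gamma$ independent of the views,
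$$c(S)=\mathbb E_q\operatorname{per}_q+R\,\Pr[F_q(X)\ne F_{q'}(X)],\tag{4}$$
$$\operatorname{sep}(S)=\mathbb E\big(F_q(X)-F_q(-X)\big)^2\le4\,\mathbb E_q\operatorname{Var}_\gamma F_q.\tag{5}$$

### 4.2 Completeness

Take $a_q$ from Proposition 7(a). Let $S$ consist of the pairs $(q,C)$ such that $\langle\theta(a_q),\cdot\rangle>0$ on $C$. It contains exactly one vertex of each antipodal pair.

The function $F_q$ jumps only across $\theta(a_q)^\perp$, so $\operatorname{per}_q=1$. For neighbouring views, write $\theta=\theta(a_q)$ and $\theta'=\theta(a_{q'})$. Then
$$\Pr_X[F_q(X)\ne F_{q'}(X)]=\frac{\angle(\theta,\theta')}\pi\le\frac12\left|\frac\theta{|\theta|}-\frac{\theta'}{|\theta'|}\right|\le\frac{|\theta-\theta'|}{|\theta|}\le\frac{\sqrt{14}}R.$$
By (4), $c(S)\le5$.

### 4.3 Soundness

For $0<\rho<1$, put $\sigma=\sqrt{1-\rho^2}$, and let $\phi_\sigma$ be the density of $N(0,\sigma^2I_d)$. For a bounded measurable function $F$, define its smoothed gradient by
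$$D_\rho F(x)=\big(\nabla(F*\phi_\sigma)\big)(\rho x)=\sigma^{-1}\,\mathbb E_{Z\sim\gamma}\big[Z\,F(\rho x+\sigma Z)\big].$$

**Lemma 8.**

(a) Every bounded measurable $F$ satisfies $\operatorname{Var}_\gamma F=\int_0^12\rho\;\mathbb E|D_\rho F(X)|^2\,d\rho$.

(b) For all $q$ and $x$, we have $|D_\rho F_q(x)|\le1/(\sigma\sqrt{2\pi})$.

(c) There is a representation $D_\rho F_q(x)=\sum_{a\in A_q}f_{\rho,x}(q,a)\,\theta(a)$ with
$$\mathbb E_X\sum_a|f_{\rho,X}(q,a)|\le\operatorname{per}_q/\sqrt\pi.$$

*Proof.* (a) We have $D_\rho F=\rho^{-1}\nabla T_\rho F$, where $T_\rho F(x)=\mathbb EF(\rho x+\sigma Z)$ is the Gaussian noise operator. Let $W_k$ be the squared $L^2(\gamma)$ norm of the degree-$k$ Hermite part of $F$. Then
$$\mathbb E|D_\rho F(X)|^2=\sum_{k\ge1}k\rho^{2k-2}W_k.$$
Since $\int_0^12k\rho^{2k-1}d\rho=1$, the integral equals $\sum_{k\ge1}W_k=\operatorname{Var}_\gamma F$.

(b) Since $0\le F_q\le1$, every unit vector $y$ satisfies
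$$\langle D_\rho F_q(x),y\rangle\le\sigma^{-1}\,\mathbb E\max(\langle Z,y\rangle,0)=1/(\sigma\sqrt{2\pi}).$$

(c) Apply the divergence theorem on each cell. The Gaussian decay leaves no contribution from infinity. We obtain
$$D_\rho F_q(x)=\sum_{h\in\mathcal H_q}b_h(x)\,\nu_h,\qquad b_h(x)=\int_hJ_{q,h}(z)\,\phi_\sigma(\rho x-z)\,dz,$$
where $dz$ is $(d-1)$-dimensional Lebesgue measure. Because $\rho^2+\sigma^2=1$, we have $\mathbb E_X\phi_\sigma(\rho X-z)=\phi_1(z)$. On $h$, the measure $\phi_1(z)\,dz$ equals $(2\pi)^{-1/2}\,d\gamma_h$. Hence
$$\mathbb E_X\sum_h|b_h(X)|\le\operatorname{per}_q/\sqrt{2\pi}.$$
Each $\nu_h$ equals $\pm\theta(a)/|\theta(a)|$ for some $a\in A_q$, and $1/|\theta(a)|\le\sqrt2$. This gives the representation. ∎

Now suppose $\varphi$ is unsatisfiable, and let $S$ be arbitrary. For each fixed $\rho$ and $x$, apply Proposition 7(b) to
$$\tau_q=D_\rho F_q(x),\qquad \kappa=1/(\sigma\sqrt{2\pi}),$$
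with the coefficients of Lemma 8(c). Averaging over $x\sim\gamma$ gives
$$\mathbb E|D_\rho F_q(X)|^2\le\frac32\,\mathbb E|D_\rho(F_q-F_{q'})(X)|^2+\frac9{\sqrt2\,\pi\sigma R}\,\mathbb E_q\operatorname{per}_q.$$
Multiply by $2\rho$ and integrate over $(0,1)$. We have $\int_0^1(2\rho/\sigma)\,d\rho=2$ and $18/(\sqrt2\,\pi)<5$. So Lemma 8(a) gives
$$\mathbb E_q\operatorname{Var}_\gamma F_q\le\frac32\,\mathbb E\operatorname{Var}_\gamma(F_q-F_{q'})+\frac5R\,\mathbb E_q\operatorname{per}_q.$$
Since $\operatorname{Var}_\gamma(F_q-F_{q'})\le\Pr_X[F_q(X)\ne F_{q'}(X)]$, the right side is at most $5c(S)/R$ by (4). With (5), we conclude that
$$\operatorname{sep}(S)\le20\,c(S)/R.$$

### 4.4 Size and rational weights

Each view has at most $\sum_{k\le d}\binom{|A|}k\le(|A|+1)^d$ cells. By (1),
$$\log|V|\le\log|Q|+d\log(|A|+1)=O\big(R^4\log^3R\cdot\log n+R^{10}\log^6R\big).$$
We list the cells of a view by inserting hyperplanes one at a time and testing sign patterns by linear programming. Facets correspond to pairs of cells whose sign patterns differ at exactly one hyperplane. This takes time $2^{\operatorname{poly}(R)}$ per view.

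Every Gaussian measure in the construction has the form $\gamma(K)$, where
$$K=\{x:\langle b,x\rangle>0\text{ for all }b\in\mathcal B\}.$$
Here $\mathcal B$ consists of at most $2|A|$ nonzero integer vectors with $\operatorname{poly}(R)$-bit entries. This is immediate for cells and their intersections. For a facet $D$ in a hyperplane $h$ with integer normal $b_0$, use $\gamma_h(D)=\gamma(D+\mathbb Rb_0)$ and replace each other normal $b$ by $|b_0|^2b-\langle b,b_0\rangle b_0$.

Linear programming decides whether $K$ is empty. If it is not, Cramer's rule gives a solution of the system $\langle b,x\rangle\ge1$, $b\in\mathcal B$, of norm at most $2^{\operatorname{poly}(R)}$. So $K$ contains a ball of radius $2^{-\operatorname{poly}(R)}$ inside the unit ball, and $\gamma(K)\ge2^{-\operatorname{poly}(R)}$.

It therefore suffices to compute $\gamma(K)$ with additive error $2^{-\operatorname{poly}(R)}$. Use a Riemann sum of mesh $\eta=2^{-\operatorname{poly}(R)}$ in a centred box of side $\operatorname{poly}(R)$. The grid cubes meeting a bounding hyperplane have total Gaussian measure $O(|A|\sqrt d\,\eta)$. The Gaussian tail outside the box and the variation of the density within a cube are also small enough, for suitable polynomials. The grid has $2^{\operatorname{poly}(R)}$ points. We thus obtain a dyadic rational in $[\gamma(K),2\gamma(K)]$ in time $2^{\operatorname{poly}(R)}$.

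Use these rationals in place of the Gaussian measures, with the same value for $C$ and $-C$, and renormalize $\mu$. Every capacity grows by a factor between $1$ and $2$. Every vertex mass grows by a factor of at most $2$. The constants $5$ and $20$ above become $10$ and $40$. The total time is $|Q|^{O(1)}2^{\operatorname{poly}(R)}=n^{\operatorname{poly}(R)}$. This proves Theorem 3. ∎

## 5. Proof of Theorem 1

From the instance of Theorem 3 we obtain an instance of each problem. Its optimum is at most $10$ if $\varphi$ is satisfiable, and at least $R/40$ otherwise.

**Sparsest Cut.** Put demand $2\mu(x)$ on each pair $\{x,-x\}$. The objective is then $c(S)/\operatorname{sep}(S)$.

**Multicut.** Take the pairs $\{x,-x\}$. In the satisfiable case, the edges leaving $S$ form a multicut. In the unsatisfiable case, take a multicut of capacity $z$. Put each remaining component into $S$ independently with probability $1/2$. Then $\mathbb E\,c(S)\le z/2$ and $\mathbb E\operatorname{sep}(S)=1/2$, so $z\ge R/40$.

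**Min UnCut.** Replace each edge by a path of two edges, each with the original capacity. Add an edge $\{x,-x\}$ of capacity $R$ for each antipodal pair. For a bipartition $(S,V\setminus S)$, the best placement of the new middle vertices leaves uncut capacity exactly $c(S)$ on the paths. If an antipodal edge is uncut, the cost is at least $R$. Otherwise $\operatorname{sep}(S)=1$ and the cost is $c(S)$.

Now take $R=\lceil\log_2n\rceil$. The reduction runs in time $2^{\operatorname{polylog}n}$. After padding with isolated vertices, each instance has $\log N=\Theta(R^{10}\log^6R)$. The gap is
$$\frac R{400}=\Theta\!\left(\frac{(\log N)^{1/10}}{(\log\log N)^{3/5}}\right).$$
A polynomial-time algorithm with a smaller ratio would decide 3SAT in quasi-polynomial time. ∎

## 6. Proof of Theorem 2

Fixed-to-Single is equivalent to minimizing $c(U)$ over vertex sets $U$ that avoid the root and meet every group. We first convert Theorem 3 into a rooted gadget, and then compose the gadget with Set Cover.

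### The rooted gadget

Let $r=\lceil\log_2R\rceil$ and $L=2^r\ge R$. The gadget has vertex set $V^r\cup\{s\}$, with root $s$. Write $\mu^r$ for the product measure.

- If $x,y\in V^r$ differ only in coordinate $i$, join them with capacity $\frac Lr\,c(x_i,y_i)\prod_{j\ne i}\mu(x_j)$.
- Join $s$ to each $x\in V^r$ with capacity $L\mu^r(x)$.

Let $c^*$ be its cut function. An *orbit* is a set $O=\{(\pm x_1,\dots,\pm x_r)\}$. It has $L$ elements of equal measure, which we identify with the vertices of an $r$-cube.

**Lemma 9.** If $\varphi$ is satisfiable, some $U\subseteq V^r$ meets every orbit and has $c^*(U)\le21$. If $\varphi$ is unsatisfiable, every $U\subseteq V^r$ satisfies
$$c^*(U)\ge\frac R{20}\sum_{O:\ O\cap U\ne\emptyset}\mu^r(O).$$

*Proof.* In the satisfiable case take $U=S^r$, which meets every orbit. Since $\mu(S)=1/2$,
$$c^*(U)=r\cdot\frac Lr\cdot c(S)\,2^{-(r-1)}+L\,2^{-r}\le21.$$

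In the unsatisfiable case, let $x^{(i)}$ denote $x$ with coordinate $i$ negated. Apply Theorem 3 in coordinate $i$, for every choice of the other coordinates. This gives
$$c^*(U)\ge\frac Lr\cdot\frac R{40}\sum_{i=1}^r\mu^r\{x:\text{ exactly one of }x,x^{(i)}\text{ lies in }U\}+L\mu^r(U).$$
An orbit $O\subseteq U$ contributes $L\mu^r(O)\ge R\mu^r(O)$ to the last term. If $U$ meets $O$ without containing it, then $U$ cuts at least $r$ edges of that cube, because the $r$-cube is $r$-edge-connected. Such an orbit contributes at least $2r\mu^r(O)/L$ to the sum over $i$. Its contribution to the right side is therefore at least $\frac R{20}\mu^r(O)$. ∎

### Composition with Set Cover

Pad $\varphi$ to length $n'=\max(n,|V|^r)$ and apply the Set Cover reduction, obtaining a threshold $k$. Take one copy of the gadget for each set of the Set Cover instance, and identify all the roots.

For each element $p$ and each orbit $O$, create a group. It is the union of the copies of $O$ in the gadgets of all sets containing $p$. The number $N$ of vertices plus groups is $(n')^{O(1)}$, with an exponent independent of $R$.

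If $\varphi$ is satisfiable, use the set from Lemma 9 in each gadget of a cover of size at most $k$. This meets every group and costs at most $21k$.

Suppose $\varphi$ is unsatisfiable and $U$ meets every group. For each orbit $O$, the sets whose copy of $O$ meets $U$ form a cover. So there are at least $\beta k\log n'$ of them. Summing Lemma 9 over all gadgets shows that $U$ costs at least
$$\frac R{20}\sum_O\mu^r(O)\,\beta k\log n'=\frac{\beta Rk\log n'}{20}.$$

The gap is thus $\Omega(R\log N)$, with an absolute implied constant. For constant $R$ the reduction takes polynomial time, which proves part 1 for Fixed-to-Single. For $R=\lceil\log_2n\rceil$ it takes quasi-polynomial time, and $\log N=O(R^{10}\log^7R)$. Hence $R\ge(\log N)^{1/10-o(1)}$, which proves part 2 for Fixed-to-Single.

A group $T\cup\{s\}$ is split exactly when some vertex of $T$ is separated from $s$. Adding the root to every group therefore gives an equivalent instance of Steiner Multicut, which is a special case of Requirement Cut. The reductions of [BKS] quoted in the introduction give the remaining three problems. ∎

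## 7. What remains open

We do not claim that the exponents are optimal. Under the assumption of Theorem 1, the right exponent of $\log N$ lies in $[1/10,1/2]$ for Sparsest Cut and Min UnCut, in $[1/10,1]$ for Multicut, and in $[11/10,2]$ for Steiner Multicut. The proof does not cover *uniform* Sparsest Cut, because it gives no lower bound on cuts that depend only on the view.
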